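# The Dolgachev–Reider conjecture on congruences of lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the universal rank two bundles on the Grassmannian of lines in $\mathbb P^3$ remain slope semistable on every smooth surface not contained in a hyperplane, as conjectured by Dolgachev and Reider. We also determine all smooth surfaces on which they fail to be stable. It follows that the order $m$ and class $n$ of any smooth congruence other than a plane satisfy the sharp inequalities $m\le 3n$ and $n\le 3m$. The main tool is an inequality obtained from the null-planes of the congruence.

## 1. Introduction

We work over $\mathbb C$. Let $V$ be a four-dimensional vector space, let $\mathbb P^3$ be the space of its one-dimensional subspaces, and let $G=\mathrm{Gr}(2,V)\subset\mathbb P^5$. Write
$$0\to U\to V\otimes\mathcal O_G\to Q\to 0$$
for the tautological sequence, and put $E=U^\vee$.

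A *smooth congruence* is a smooth irreducible projective surface $S\subset G$. The lines $\ell_s\subset\mathbb P^3$, $s\in S$, are its *rays*. Its *order* $m=c_2(Q|_S)$ is the number of rays through a general point. Its *class* $n=c_2(E|_S)$ is the number of rays in a general plane. The pair $(m,n)$ is its *bidegree*. We write $H$ for the hyperplane class, $K$ for the canonical class, and $d=H^2=m+n$. Stability always means slope stability with respect to $H$.

The following conjecture is due to Dolgachev and Reider [DR]; see also [AC].

**Conjecture.** *If a smooth congruence $S$ is not contained in a hyperplane of $\mathbb P^5$, then $E|_S$ is semistable.*

By Bogomolov's inequality, the conjecture implies $m\le 3n$. It therefore bears on the classical question of which bidegrees occur for smooth congruences.

**Previous results.** Gross [G] proved a general bound of the form $m\le O(n^{4/3})$, and obtained $m\le 3n$ under additional hypotheses. Arrondo and Cobo [AC] proved the conjecture for $d\le 10$. To my knowledge, these are the best earlier results, and no linear bound for $m$ in terms of $n$ was known for all smooth congruences.

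**New results.** We prove the conjecture in all degrees, in a more precise form. By a *scroll* we mean a $\mathbb P^1$-bundle over a curve whose fibres are lines in $\mathbb P^5$.

**Theorem 1.** *Let $S$ be a smooth congruence of bidegree $(m,n)$. Then $E|_S$ fails to be stable if and only if one of the following holds:*

- (a) *all rays meet a fixed line, and $m\ge n$;*
- (b) *$S\cong\mathbb P^2$ and $(m,n)=(3,1)$;*
- (c) *$S$ is a scroll of bidegree $(2,2)$ or $(3,3)$.*

*It fails to be semistable if and only if all rays meet a fixed line and $m=n+1$.*

The lines meeting a fixed line form a hyperplane section of $G$, so Theorem 1 proves the conjecture. Duality in $\mathbb P^3$ exchanges $E$ with $Q$ and $m$ with $n$, and gives the corresponding theorem for $Q|_S$.

**Corollary 2.** *Every smooth congruence other than a plane satisfies $m\le 3n$ and $n\le 3m$.*

The constant $3$ is optimal. The chords of a twisted cubic and of an elliptic quartic form smooth congruences of bidegrees $(1,3)$ and $(2,6)$ respectively [AG].

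**The method.** We use a construction from Dolgachev's paper on 15-nodal quartics [D, §2.2], which follows Sturm and Jessop. Two incident rays span a *null-plane* and meet at its *centre*. The centres of the null-planes through a point $P$ sweep out a surface $(P)$. In [D], these surfaces form the web of quadrics whose discriminant is the 15-nodal quartic.

A line subsheaf of $E|_S$ marks a point on a general ray. A null-plane through $P$ then contains three distinguished points: $P$ and the marked points of its two rays. We compute the degree of the locus on $(P)$ where these points are collinear, after removing the diagonal. This degree is nonnegative, which gives our main inequality (Theorem 5). Together with Castelnuovo's bound, it excludes a destabilizing subsheaf whose marked points fill a nonplanar surface. The remaining cases are treated directly.

Besides Bertini's theorems, the Hodge index theorem and basic intersection theory [F], we use the following standard results.

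1. An integral projective curve of degree $q$ has geometric genus $g\le (q-1)(q-2)/2$, with equality only for smooth plane curves. If it spans $\mathbb P^3$, then $q\geq 3$ and $g\le (q-2)^2/4$ (Castelnuovo) [ACGH, Ch. III].
2. A smooth plane curve of degree $c\ge4$ has a unique $g^2_c$. Hence isomorphisms between such curves are linear [ACGH, Appendix A].
3. If $K+H$ is not nef, then $S$ is a scroll, or $S\cong\mathbb P^2$ and $d\le4$. This follows from the classification of extremal rays on surfaces [KM, §1.3].
4. A semistable rank two bundle on a smooth projective surface satisfies $c_1^2\le4c_2$ (Bogomolov) [B].

## 2. Line subsheaves and marked points

There are two kinds of planes in $G$. On the plane of lines through a point, which has bidegree $(1,0)$, the bundle $E$ restricts to $\mathcal O\oplus\mathcal O(1)$. On the plane of lines in a plane, which has bidegree $(0,1)$, it restricts to the stable bundle $T_{\mathbb P^2}(-1)$. Both agree with Theorem 1.

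**From now on $S$ is not a plane**, and $U,E,Q$ denote the restrictions to $S$.

A saturated line subsheaf of $E$ gives an exact sequence
$$0\to\mathcal O(A)\to E\to\mathcal I_Z(B)\to0, \tag{1}$$
where $Z$ is a finite scheme, $A+B=H$, and $n=A\cdot B+\operatorname{length}Z$. Put
$$q=B\cdot H,\qquad \delta=(A-B)\cdot H=d-2q .$$
The bundle $E$ is stable if and only if $\delta<0$ for every sequence (1). It is semistable if and only if $\delta\le0$ for every such sequence.

Dualizing (1) gives a map
$$x:\mathcal O(-B)\to U\subset V\otimes\mathcal O_S$$
with zero scheme $Z$. It defines a morphism
$$\varphi=[x]:S\setminus Z\to\mathbb P^3,\qquad \varphi(s)\in\ell_s .$$
The corresponding linear system has no fixed component, so $B$ is nef. Conversely, any rational map $\varphi$ with $\varphi(s)\in\ell_s$ arises from a sequence (1).

Let $\Sigma$ be the closure of the image of $\varphi$. Since $S$ is not a plane, $\Sigma$ is a curve or a surface.

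**Lemma 3.** *If $\Sigma$ lies in a plane $\Pi$, then $|A|$ contains a divisor that lies scheme-theoretically in the plane $\Pi^*\subset G$ of lines in $\Pi$.*

*Proof.* An equation $f\in V^\vee$ of $\Pi$ gives a section of $E$ with zero scheme $S\cap\Pi^*$. This section is nonzero because $S\ne\Pi^*$. Its image in $\mathcal I_Z(B)$ is $f(x)=0$, so it is a section of $\mathcal O(A)$. Take its divisor. ∎

**Lemma 4.** *If $\Sigma$ is a surface, then $B^2>0$, and*
$$R=\{(s,t)\in(S\setminus Z)^2:\varphi(s)=\varphi(t)\}$$
*has dimension at most $2$.*

*Proof.* The divisors of two general planes have no common component and meet outside $Z$, so $B^2>0$. The map $\varphi$ is generically finite, so only finitely many of its fibres have dimension one. Each of these contributes a set of dimension $2$ to $R$. The rest of $R$ has finite fibres over $\Sigma$. ∎

## 3. The null-plane inequality

Let
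$$\Theta=(d-4)H-K .$$
This is the classical double-point class of a general projection of $S$ to $\mathbb P^3$.

**Theorem 5.** *For every sequence (1) for which $\Sigma$ is a surface,*
$$\Theta\cdot(B-A)\ \ge\ n(n-1).$$

### 3.1. The threefold of incident rays

Let $W$ be the blow-up of $S\times S$ along the diagonal, with exceptional divisor $\Delta$. Subscripts $1$ and $2$ denote pullback from the two factors.

Consider the composite
$$u:U_1\to V\otimes\mathcal O\to Q_2 .$$
On $G\times G$ its zero scheme is the diagonal. Since $S$ is embedded in $G$, the same holds on $S\times S$. On $W$, it therefore induces a nowhere vanishing map
$$\bar u:U_1\to Q_2(-\Delta).$$

The determinant of $\bar u$ is not identically zero. Otherwise any two rays would meet, the linear span of $S$ would be isotropic for the Plücker form, and $S$ would be a plane.

Let $Y\subset W$ be the Cartier divisor $\det\bar u=0$. It may be reducible or nonreduced. Locally, $\bar u$ has matrix $\operatorname{diag}(1,h)$ in suitable bases, where $h$ is an equation of $Y$. So on $Y$ there is an exact sequence of vector bundles
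$$0\to\mathcal O(-\alpha)\to U_1\xrightarrow{\ \bar u\ }Q_2(-\Delta)\to\mathcal O(\beta-\Delta)\to0, \tag{2}$$
which defines classes $\alpha,\beta\in\operatorname{Pic}Y$. Taking determinants gives
$$\alpha+\beta=H_1+H_2-\Delta. \tag{3}$$

The line bundles $\mathcal O(\alpha)$ and $\mathcal O(\beta)$ are quotients of $E_1$ and $Q_2$, so they are globally generated. The corresponding morphisms send a pair of incident rays to its centre and to its null-plane. The null-planes form the rank three bundle
$$\mathcal P=\ker\big(V\otimes\mathcal O_Y\to\mathcal O(\beta)\big),\qquad \det\mathcal P=\mathcal O(-\beta).$$

**Lemma 6.** *For every divisor $D$ on $S$ and $i=1,2$, the following hold on $[Y]$:*
$$\alpha\beta D_i=\Theta\cdot D,\qquad \alpha^2\beta=\Theta\cdot H-n(n-1).$$

*Proof.* Let $\pi:\mathbb P(U_1)\to W$ be the bundle of one-dimensional subspaces, with tautological subbundle $\mathcal O(-\xi)$. By the local form of $\bar u$, the zero scheme of the composite
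$$\mathcal O(-\xi)\to\pi^*U_1\to\pi^*Q_2(-\Delta)$$
maps isomorphically onto $Y$, and $\xi$ restricts to $\alpha$ on it. This zero scheme has codimension two, so its class is $c_2(\pi^*Q_2(\xi-\Delta))$.

We have $\pi_*\xi^{j+1}=c_j(Q_1)$, because $c(U)^{-1}=c(Q)$. Hence, on $W$,
$$\alpha^k\cdot[Y]=c_{k+1}\big(Q_1\oplus Q_2(-\Delta)\big).$$
Let $o$ be the numerical class of a point of $S$. The total Chern class of the bundle on the right is
$$(1+H_1+mo_1)\big(1+(H_2-2\Delta)+(mo_2-H_2\Delta+\Delta^2)\big).$$
Pullbacks from the two factors agree on $\Delta$, so we omit their subscripts in products with $\Delta$. We obtain
$$\begin{aligned}
\alpha\cdot[Y]&=m(o_1+o_2)+H_1H_2-3H\Delta+\Delta^2,\\
\alpha^2\cdot[Y]&=m(o_1H_2+o_2H_1)-(2m+d)\,o\Delta+H\Delta^2,\\
\alpha^3\cdot[Y]&=mo_1(mo_2-H_2\Delta+\Delta^2).
\end{aligned}$$

The normal bundle of the diagonal is $T_S$. Thus $\Delta$ has zero product with every codimension three class pulled back from $S\times S$, and
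$$\Delta^2o_i=-1,\qquad \Delta^2D_iD'_j=-D\cdot D',\qquad \Delta^3D_i=K\cdot D .$$
These rules give the following numbers on $[Y]$:
$$\begin{aligned}
\alpha(H_1+H_2)D_i&=(m+d-2)\,H\cdot D,\\
\alpha\Delta D_i&=(3H+K)\cdot D,\\
\alpha^2D_i&=(m-1)\,H\cdot D,\\
\alpha^2\Delta&=2m+d+K\cdot H,\\
\alpha^3&=m(m-1).
\end{aligned}$$
Substituting $\beta=H_1+H_2-\Delta-\alpha$ from (3), we get
$$\alpha\beta D_i=\big((d-4)H-K\big)\cdot D$$
and, using $m=d-n$,
$$\begin{aligned}
\alpha^2\beta&=2(m-1)d-(2m+d+K\cdot H)-m(m-1)\\
&=d(d-4)-K\cdot H-n(n-1).\qquad∎
\end{aligned}$$

The number $\alpha^2\beta$ is twice the degree of the surface $(P)$ in [D, §2.2], since our pairs of rays are ordered. For the quintic del Pezzo congruence of bidegree $(2,3)$ it equals $10-6=4$, in agreement with the fact that $(P)$ is then a quadric.

### 3.2. Proof of Theorem 5

The section $x_1\wedge x_2$ vanishes on the diagonal. Dividing by the equation of $\Delta$ gives
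$$\omega\in H^0\big(W,\ \Lambda^2V\otimes\mathcal O(B_1+B_2-\Delta)\big).$$

**Step 1: on $Y$, the section $\omega$ takes values in $\Lambda^2\mathcal P$.**

Near a point of $\Delta$, use the same trivialization of $\mathcal O(B)$ on both factors, and let $\varepsilon$ be a local equation of $\Delta$. Then $x_1-x_2=\varepsilon y$ for a regular $V$-valued function $y$, and $\omega=y\wedge x_2$.

On $Y$ we have $x_2\in U_2\subset\mathcal P$. The image of $y$ in $Q_2$ is $u(x_1)/\varepsilon=\bar u(x_1)$, which maps to zero in $\mathcal O(\beta)$ by (2). So $y\in\mathcal P$ as well. Away from $\Delta$, the same argument applies with $\varepsilon=1$.

Wedge product with $\omega$ therefore defines a homomorphism
$$\psi:\mathcal P\to\det\mathcal P\otimes\mathcal O(B_1+B_2-\Delta)=\mathcal O_Y(L).$$
By (3),
$$L=B_1+B_2-\Delta-\beta=\alpha-A_1-A_2. \tag{4}$$
Since $\mathcal P$ has rank three, $\psi$ is nonzero wherever $\omega$ is nonzero.

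**Step 2: $\psi$ is nonzero at a general point of each irreducible component $J$ of $Y$.**

Give $J$ its reduced structure. It has dimension three. Off $\Delta$, the zeros of $\omega$ lie in
$$R\cup(Z\times S)\cup(S\times Z),$$
which has dimension at most two by Lemma 4. This proves the claim if $J\neq\Delta$.

At a point of $\Delta$ given by a tangent vector $\tau$, the value of $\omega$ is $dx(\tau)\wedge x$, up to a nonzero scalar. This is nonzero for general $\tau$, because $\varphi$ is not constant. So the claim also holds if $J=\Delta$.

**Step 3: $L\cdot\beta\cdot[J]$ is represented by an effective one-cycle, possibly zero.**

By Step 2, the set
$$\Omega=\{(j,[v])\in J\times\mathbb P^3:\ v\in\mathcal P_j,\ \psi_j(v)=0\}$$
is a proper closed subset of the irreducible fivefold $\mathbb P(\mathcal P|_J)$. Hence $\dim\Omega\le4$, and its fibre over a general $[v]\in\mathbb P^3$ has dimension at most one.

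A general $v\in V$ gives a nonzero section of $\mathcal O_J(\beta)$. Let $J_v$ be its zero divisor. On $J_v$ the vector $v$ is a section of $\mathcal P$, so $\psi(v)$ is a section of $\mathcal O(L)|_{J_v}$. Its zero set is the fibre of $\Omega$ over $[v]$, so it contains no component of $J_v$. This proves the claim.

**Conclusion.** Since $\alpha$ is nef, $\alpha\beta L\cdot[J]\ge0$ for every $J$. Sum these inequalities with the multiplicities of the components in $Y$. By (4) and Lemma 6,
$$0\le\alpha\beta(\alpha-A_1-A_2)\cdot[Y]=\Theta\cdot H-n(n-1)-2\,\Theta\cdot A .$$
Since $H-2A=B-A$, this proves Theorem 5. ∎

Equality can occur. For the chords of a twisted cubic we have $S\cong\mathbb P^2$, $H=\mathcal O(2)$, $\Theta=\mathcal O(3)$ and $n=3$. A general section of $E$ gives $A=0$, and both sides equal $6$.

## 4. The case where $\Sigma$ is a surface

**Proposition 7.** *Suppose $\Sigma$ is a surface and $\delta\ge0$. Then $\delta=0$, $S\cong\mathbb P^2$ and $(m,n)=(3,1)$.*

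*Proof.* We have $0<q\le d/2$. The Hodge index theorem gives $B^2\le q^2/d\le q/2$, so
$$n\ \ge\ A\cdot B\ =\ q-B^2\ \ge\ q/2 . \tag{5}$$
In particular,
$$n\ge1,\qquad d=2q+\delta\le4n+\delta. \tag{6}$$

Let $\Gamma$ be a general hyperplane section of $S$. It is a smooth irreducible curve disjoint from $Z$, and its genus $g$ satisfies $2g-2=(K+H)\cdot H$.

Two distinct points impose two independent conditions on hyperplanes. By Lemma 4, $\Gamma$ therefore contains only finitely many pairs of distinct points with the same image under $\varphi$. Thus $\varphi$ maps $\Gamma$ birationally onto a curve of degree $q$.

This curve has the same linear span as $\Sigma$. Indeed, a nonzero section of $\mathcal O(B)$ cannot vanish on $\Gamma$, because $q<d$.

**Case 1: $\Sigma$ is not a plane.** We derive a contradiction.

Here $q\ge3$ and $d\ge6$. Castelnuovo's bound gives
$$2g-2\le\frac{q(q-4)}2\le\frac{d(d-8)}8. \tag{7}$$

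We first show that $K+H$ is nef. If not, then $S$ is a scroll, since $d\ge6$. Let $F$ be a fibre and write $B\equiv bH+jF$. The integer $b=B\cdot F$ is positive, because $B$ is nef and $B^2>0$. But $q=bd+j$, so
$$B^2=b^2d+2bj=b(2q-bd)\le0,$$
contradicting Lemma 4.

Put $\theta=A-B$. Then
$$\theta\cdot H=\delta,\qquad \theta^2=d-4A\cdot B\ge d-4n.$$
Since $\Theta=(d-3)H-(K+H)$, Theorem 5 says that
$$(K+H)\cdot\theta\ \ge\ (d-3)\delta+n(n-1). \tag{8}$$

For an upper bound, set $t=2(n+\delta)/d$. Then $(tH-\theta)\cdot H=2n+\delta>0$, and
$$(tH-\theta)^2=2nt+\theta^2\ \ge\ \frac{4n^2}{d}+d-4n=\frac{(d-2n)^2}{d}\ \ge\ 0 .$$
By the Hodge index theorem, $tH-\theta$ has nonnegative product with the nef class $K+H$. Using (7), then (6), and then $n\le d$, we obtain
$$\begin{aligned}
(K+H)\cdot\theta\ \le\ t(2g-2)\ &\le\ \frac{(n+\delta)(d-8)}4\\
&\le\ n(n-2)+\frac{\delta(n+d-8)}4\\
&\le\ n(n-2)+\frac{\delta(d-4)}2 .
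\end{aligned}$$
Comparing with (8) gives $n+\delta(d-2)/2\le0$. This is impossible, since $n\ge1$ and $\delta\ge0$.

**Case 2: $\Sigma$ is a plane.**

Now $q\ge2$ and $2g-2\le q(q-3)$. Put $a=A\cdot H=q+\delta$. By Lemma 3, $A$ is represented by a plane curve of degree $a$, possibly nonreduced. Adjunction gives $(K+A)\cdot A=a(a-3)$.

By Bertini's theorem, a general member of the system defining $\varphi$ is integral, so $(K+B)\cdot B\ge-2$. Therefore
$$\begin{aligned}
q(q-3)\ \ge\ 2g-2&=(K+A)\cdot A+(K+B)\cdot B+2A\cdot B\\
&\ge a(a-3)-2+2A\cdot B .
\end{aligned}$$
Since $a\ge q\ge2$, we have $a(a-3)\ge q(q-3)$, with equality only if $a=q$. Also $A\cdot B\ge q/2\ge1$ by (5). It follows that $a=q=2$ and $A\cdot B=1$.

Thus $\delta=0$, $d=4$ and $B^2=1$. By the Hodge index theorem $H\equiv2B$, so $B$ is ample. Since $\varphi$ dominates a plane and $B^2=1$, the scheme $Z$ is empty and $\varphi$ is birational. It is also finite, so it is an isomorphism onto $\mathbb P^2$. Finally, $n=A\cdot B=1$ and $m=3$. ∎

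## 5. The case where $\Sigma$ is a curve

Here every ray meets $\Sigma$. Such congruences were classified by Arrondo and Gross [AG]. We give direct proofs of the facts we need.

**Proposition 8.** *If $\Sigma$ is a line, then $n\ge 1$ and $\delta=m-n\le1$.*

*Proof.* The scheme $Z$ is the base scheme of a pencil without fixed components, so it has length $B^2$. Hence $n=A\cdot B+B^2=q\geq 1$, and $\delta=d-2n=m-n$.

Two independent linear forms vanishing on $\Sigma$ give two nonzero sections of $\mathcal O(A)$, as in Lemma 3. Their common zero scheme is contained in the reduced point $[\Sigma]\in G$. Thus $A^2\le1$, and $\delta=A^2-B^2\le1$. ∎

**Proposition 9.** *Suppose $\Sigma$ is a curve of degree $c\ge2$ and $\delta\ge0$. Then $\delta=0$, $c\le3$, and $S$ is a scroll of bidegree $(c,c)$.*

*Proof.* First, $Z$ is empty. A point $z\in Z$ would be a point of indeterminacy of $\varphi$. The fibre over $z$ of the closure of the graph would then be positive-dimensional, hence equal to $\Sigma$. This fibre lies in $\ell_z$, contradicting $c\ge2$.

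Let $\nu:C\to\Sigma$ be the normalization, and let $\gamma$ be the genus of $C$. The morphism $\varphi$ lifts to $\rho:S\to C$. So the inclusion $S\subset G$ factors through a closed embedding of $S$ in the $\mathbb P^2$-bundle
$$X=\{(y,\ell)\in C\times G:\nu(y)\in\ell\}\longrightarrow C .$$

Let $F$ be the class of a fibre. On $X$ we have $H^2F=1$ and $H^3=2c$. The second equality holds because the lines meeting $\Sigma$ form a hypersurface of class $cH$ in the quadric $G$.

On $S$ we have $B\equiv cF$. Let $e\ge1$ be the intersection number $H\cdot F$ on $S$. Then
$$n=q=ce,\qquad m=n+\delta,\qquad S\equiv eH+\delta F\ \text{ on }X .$$

We compute $c_2(N_{S/G})$. The bundle $T_G|_S=E\otimes Q$ is an extension of $Q(B)$ by $Q(A)$, and
$$T_{X/C}|_S=\mathcal Hom\big(U/\mathcal O(-B),\,Q\big)=Q(A).$$
Hence, in the Grothendieck group of $S$,
$$[N_{S/G}]=[Q(B)]-[\rho^*T_C]+[N_{S/X}].$$
Since $c_2(Q(B))=m+q=d$, the total Chern class is numerically
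$$c(N_{S/G})=(1+H+2cF+d\,o)\big(1+(2\gamma-2)F\big)(1+eH+\delta F).$$
With $w=2c+2\gamma-2$, this gives
$$c_2(N_{S/G})=2en+(2e+1)\delta+e(e+1)w .$$

By the self-intersection formula, $c_2(N_{S/G})=m^2+n^2=(n+\delta)^2+n^2$. Equating the two expressions gives
$$\delta(\delta+2n-2e-1)+2e^2c(c-1)=e(e+1)w. \tag{9}$$
We have $2n-2e-1>0$ and $2e^2\ge e(e+1)$. The genus bound gives $w\le c(c-1)$, with equality only if $\Sigma$ is a smooth plane curve. So (9) forces $\delta=0$ and $e=1$, and $\Sigma$ is a smooth curve in a plane $\Pi$. The fibres of $\rho$ are then lines, and $S$ is a scroll of bidegree $(c,c)$.

Suppose $c\ge4$. Since $A\cdot F=1$, the divisor of Lemma 3 contains a section $A_0$ of $\rho$. The curve $A_0\subset\Pi^*$ is a smooth plane curve isomorphic to $\Sigma$, so it also has degree $c$. The isomorphism $\Sigma\to A_0$ is therefore induced by a linear isomorphism
$$M:\widehat\Pi\to\widehat\Pi^\vee,$$
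where $\widehat\Pi\subset V$ is the three-dimensional subspace underlying $\Pi$.

Each point of $\Sigma$ lies on the corresponding ray, so the quadratic form $\langle Mv,v\rangle$ vanishes on $\Sigma$. Since $c\ge4$, it vanishes identically. Thus $M$ is an invertible skew-symmetric $3\times3$ matrix, which is impossible. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Planes were treated in Section 2. Suppose $S$ is not a plane and $E$ is not stable. Choose a sequence (1) with $\delta\ge0$.

- If $\Sigma$ is a surface, Proposition 7 gives case (b) and $\delta=0$.
- If $\Sigma$ is a curve of degree at least two, Proposition 9 gives case (c) and $\delta=0$.
- If $\Sigma$ is a line, Proposition 8 gives case (a) and $\delta=m-n\in\{0,1\}$.

In particular, $\delta>0$ is possible only if all rays meet a line and $m=n+1$.

We now prove the converses.

In case (a), mark on a general ray its intersection with the fixed line. Proposition 8 gives $\delta=m-n$. So $E$ is not stable, and it is not semistable if $m>n$.

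In case (b), $H=\mathcal O_{\mathbb P^2}(2)$, and $E\otimes\mathcal O_{\mathbb P^2}(-1)$ has $c_1=c_2=0$. Its Euler characteristic is $2$, so by Serre duality it has a nonzero section. Hence $E$ is not stable.

In case (c), each fibre of the scroll is a pencil of lines in $\mathbb P^3$. Mark on each ray the centre of its pencil. This gives a sequence (1) with $Z=\varnothing$ and $B^2=0$. Thus $q=n$ and $\delta=m-n=0$, so $E$ is not stable. ∎

**Proof of Corollary 2.** If $E$ is semistable, Bogomolov's inequality gives $m+n\le4n$. Otherwise, Theorem 1 and Proposition 8 give $m=n+1$ and $n\ge1$, so again $m\le3n$. Applying this to the dual congruence gives $n\le3m$. ∎

## References

[AC] E. Arrondo and S. Cobo, *On the stability of the universal quotient bundle restricted to congruences of low degree of $\mathbb G(1,3)$*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) **9** (2010), 503–522.

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, *Geometry of Algebraic Curves*, Vol. I, Springer, 1985.

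[AG] E. Arrondo and M. Gross, *On smooth surfaces in $\mathrm{Gr}(1,\mathbb P^3)$ with a fundamental curve*, Manuscripta Math. **79** (1993), 283–298.

[B] F. Bogomolov, *Holomorphic tensors and vector bundles on projective varieties*, Math. USSR Izv. **13** (1979), 499–555.

[D] I. Dolgachev, *15-nodal quartic surfaces. I: quintic del Pezzo surfaces and congruences of lines in $\mathbb P^3$*, arXiv:1906.12295.

[DR] I. Dolgachev and I. Reider, *On rank 2 vector bundles with $c_1^2=10$ and $c_2=3$ on Enriques surfaces*, in Algebraic Geometry (Chicago, 1989), Lecture Notes in Math. **1479**, Springer, 1991, 39–49.

[F] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[G] M. Gross, *The distribution of bidegrees of smooth surfaces in $\mathrm{Gr}(1,\mathbb P^3)$*, Math. Ann. **292** (1992), 127–147.

[KM] J. Kollár and S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.
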